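\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Exit}{Exit}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{A stratified Hauptvermutung for topological manifolds}
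\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the triangulation conjecture and the Hauptvermutung hold for closed topological manifolds of every dimension, once cells are allowed to have the homotopy type of a graph. The stratified homotopy type of such a decomposition is a finitely presented category. We prove that it determines the manifold up to homeomorphism, under a fineness condition in dimension four. Two closed manifolds are thus homeomorphic exactly when they have subdivisions of the same stratified homotopy type. We also identify the homotopy types of closed manifolds of dimension at least five with the classifying spaces of finite complexes of free groups satisfying local Poincar\'e duality.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Triangulations are the oldest stratifications in topology. The open simplices of a compact triangulated manifold $M$ define a stratification $M\to P$ over a finite poset, and $M$ can be rebuilt from $P$ alone. The triangulation conjecture predicted that every manifold arises in this way, and the Hauptvermutung that any two triangulations of a manifold have isomorphic subdivisions. Together, they would have identified manifolds with certain posets, taken up to subdivision. Both statements hold up to dimension three and fail afterwards.
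\begin{itemize}
\item R. Kirby and L. Siebenmann \cite{KS} found manifolds of dimension at least five with no PL structure, and others with several.
\item In dimension four, the same failures follow from the work of M. Freedman and S. Donaldson, and A. Casson showed that Freedman's $E_8$ manifold has no triangulation of any kind (see \cite{FQ,AM}).
\item D. Galewski and R. Stern \cite{GS} and T. Matumoto \cite{Matumoto} reduced the general problem in high dimensions to a question on homology $3$-spheres. C. Manolescu \cite{Manolescu} answered it, and obtained non-triangulable manifolds in all dimensions $\geq 5$.
\end{itemize}
Stratified homotopy theory places posets at the bottom of a hierarchy. S. Douteau \cite{Douteau} constructed a model category of stratified spaces whose weak equivalences are detected by stratified homotopy groups, and its relation to exit-path $\infty$-categories \cite{Lurie} is now well understood \cite{Haine,DW,Waas}. A triangulation is a stratification for which all these groups are trivial. This suggests a question. Do the next simplest stratified homotopy types classify topological manifolds, in the way posets were expected to?

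Earlier work treats parts of this question. A. Abrams, D. Gay and R. Kirby \cite{AGK} classified smooth closed $4$-manifolds by cubes of groups up to stabilization. M. Freedman and D. Zuddas \cite{FZ} described compact topological $4$-manifolds by finite data. In high dimensions, the homotopy types of manifolds are characterized by A. Ranicki's total surgery obstruction \cite{Ranicki} and by the transversality structures of N. Levitt and A. Ranicki \cite{LR}. The principle that aspherical strata and links should force rigidity is the stratified Borel conjecture discussed by S. Weinberger \cite{Weinberger}. It was recently established for quasitoric manifolds, relative to the strata of dimension at most four, in \cite{GHMP}. These results do not provide a class of rigid stratifications which exist on all manifolds and have common subdivisions.

This paper provides such a class. A \emph{free cellulation} of a compact manifold is a finite stratification by locally flat submanifolds, arranged as the cells of a regular CW complex, in which every closed cell is a compact manifold with the homotopy type of a graph (Definition \ref{DefCellulation}). Combinatorial triangulations are examples. The first two results are the following (Theorems \ref{TheoExistence} and \ref{TheoHaupt}).

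\begin{theointro}\label{IntroExistence}
Every compact topological manifold has a free cellulation. One can choose it so that all cells of dimension other than four are balls.
\end{theointro}

\begin{theointro}\label{IntroHaupt}
Let $M$ and $M'$ be closed manifolds of any dimension, with free cellulations. Every homeomorphism $M\to M'$ is isotopic, by an arbitrarily small isotopy, to an isomorphism between free subdivisions.
\end{theointro}

The only non-trivial stratified homotopy group of a free cellulation is $s\pi_1$, which is a diagram of free groups. Its stratified homotopy type amounts to an ordinary category, the exit-path category $\Exit(M)$. This category determines the manifold, as the face poset of a triangulation does (Theorem \ref{TheoRigidity} and Corollary \ref{CoroClassification}). In dimension four we ask that the cellulation be \emph{fine} (Definition \ref{DefFine}). Fine cellulations always exist, and their subdivisions are fine.

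\begin{theointro}\label{IntroRigidity}
Let $M$ and $M'$ be closed $n$-manifolds with free cellulations, the first being fine if $n=4$. If they have the same stratified homotopy type, then they are homeomorphic. Consequently, $M$ and $M'$ are homeomorphic if and only if they have free subdivisions with equivalent exit-path categories.
\end{theointro}

The category $\Exit(M)$ is a finite complex of free groups, and it satisfies Poincar\'e duality locally. We call such a category a \emph{Poincar\'e cell category} (Definition \ref{DefPoincare}). This definition does not mention manifolds, and it characterizes their homotopy types (Theorem \ref{TheoRecognition}).

\begin{theointro}\label{IntroRecognition}
Let $n\geq 5$. A CW complex is homotopy equivalent to a closed topological $n$-manifold if and only if it is homotopy equivalent to the classifying space of a Poincar\'e cell category of dimension $n$.
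\end{theointro}

To prove Theorems \ref{IntroExistence} and \ref{IntroHaupt}, we put cellulations in general position and cut their cells into handles. Whatever the dimension of $M$, this produces four-dimensional cells over which one has no control, and these may have no handle decomposition. The main step is to show that every compact connected $4$-manifold is smoothable outside a compact submanifold with the homotopy type of a graph (Theorem \ref{TheoFour}). Concentrating a four-dimensional difficulty in a piece with free fundamental group is an idea found in Casson and Freedman's atomic surgery problems \cite{CF} and in F. Quinn's cores of $s$-cobordisms \cite{QuinnCores}. Theorems \ref{IntroRigidity} and \ref{IntroRecognition} are proved by filling in cells one at a time, using a theorem of J. Davis and J. Hillman \cite{DH}. We first multiply by an interval or by a circle, a classical device which avoids four-dimensional surgery over free groups. This precaution matters, since a failure of the disc embedding theorem for those groups has been announced in \cite{OpenAI}.

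\subsection*{Linear overview}

Section \ref{SectionCellulations} sets up the objects. Section \ref{SubComplexes} defines cellulations and describes their local structure, and section \ref{SubHomotopy} computes their stratified homotopy types.

Section \ref{SectionHaupt} is devoted to Theorems \ref{IntroExistence} and \ref{IntroHaupt}. General position is established in section \ref{SubGeneralPosition}, and four-dimensional cells are treated in section \ref{SubFour}. The two theorems are deduced in section \ref{SubHaupt}.

Section \ref{SectionRealization} goes back from homotopy types to manifolds. After the filling results of section \ref{SubFilling}, we prove Theorem \ref{IntroRigidity} in section \ref{SubRigidity} and Theorem \ref{IntroRecognition} in section \ref{SubRecognition}.

Appendix \ref{AppendixTubes} proves the symmetric form of topological transversality on which section \ref{SubGeneralPosition} relies.

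\section{Cellulations and their stratified homotopy groups}
\label{SectionCellulations}

We begin with the stratifications used in the paper, and then translate their stratified homotopy types into more concrete terms. Manifolds are topological, and submanifolds are locally flat. We write $|Q|$ for the realization of the nerve of a poset or of a category. The sphere $S^{-1}$ is empty, and the open cone on the empty space is a point. The topological Poincar\'e conjecture is used in all dimensions.

\subsection{Manifold complexes and subdivisions}
\label{SubComplexes}

\begin{defin}
A \emph{manifold complex} is a compact metrizable space $X$ with a finite partition into \emph{strata} $S_p$, $p\in P$, such that
\begin{itemize}
\item the closure $X_p$ of $S_p$, called a \emph{cell}, is a compact connected manifold with interior $S_p$,
\item the boundary $\partial X_p$ is a union of strata.
\end{itemize}
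We write $d_p=\dim X_p$, and set $q\leq p$ when $S_q\subset X_p$. A \emph{subcomplex} is a union of cells. An \emph{isomorphism} is a homeomorphism sending strata onto strata.
\end{defin}

If $q<p$ then $d_q<d_p$. Thus $P$ is a poset, and $X\to P$ is a stratified space in the sense of \cite{Douteau}. The space $X$ is built by attaching manifolds along their boundaries, so it is an ANR and inclusions of subcomplexes are cofibrations.

\begin{defin}\label{DefCellulation}
Let $X$ be a manifold complex.
\begin{itemize}
\item $X$ is \emph{flat} if $S_q$ is a locally flat submanifold of $\partial X_p$ whenever $q<p$.
\item $X$ is \emph{free} if every cell has the homotopy type of a finite graph.
\item A \emph{subdivision} of $X$ is a flat complex on the same space, each stratum of which is a locally flat submanifold of a stratum of $X$.
\end{itemize}
A \emph{cellulation} of a compact manifold $M$ is a subdivision of the complex whose strata are the components of $\Int M$ and of $\partial M$.
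\end{defin}

\begin{example}
A combinatorial triangulation is a free cellulation. So is a Heegaard splitting with a triangulated splitting surface. A complex whose cells are all balls is a regular CW complex, and is homeomorphic to $|P|$. Some cells of a cellulation of a non-triangulable manifold are therefore not balls.
\end{example}

\begin{remark}\label{RemExtend}
A composite of locally flat embeddings is locally flat. Hence a subdivision of a subdivision is a subdivision. For the same reason, a subdivision of a subcomplex of a flat complex $X$, together with the remaining strata of $X$, is a subdivision of $X$. In particular, one can subdivide the boundary of a cell without changing the cell.
\end{remark}

The local structure of a complex is read off from its poset, as for the dual cones of PL topology \cite{McCrory}. For $q\in P$, put
\[
C_q=\{t\in[0,1)^{P_{>q}}\ |\ \supp t\text{ is a chain}\}.
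\]
We stratify $C_q$ by sending $t$ to the largest element of $\{q\}\cup\supp t$. Write $C_q(p)$ for the stratum of $p$, and $C_q^{<p}$ and $C_q^{\leq p}$ for the evident unions of strata. Radial coordinates identify $C_q$ with the open cone on $|P_{>q}|$. For $q<p$, they identify $C_q^{<p}$ with the open cone on $|(q,p)|$, where $(q,p)$ is the open interval of $P$. Moreover $C_q^{\leq p}=C_q^{<p}\times[0,1)$.

\begin{prop}\label{PropTubes}
For any manifold complex $X$, there are stratum-preserving open embeddings $\tau_q\colon S_q\times C_q\to X$ such that $\tau_q(x,0)=x$ and
\begin{equation}\label{EqTubes}
\tau_q(x,t+u)=\tau_p(\tau_q(x,t),u)\qquad\text{for }q\leq p,\ t\in C_q(p),\ u\in C_p.
\end{equation}
In particular, two complexes with the same poset and the same dimensions $d_p$ are locally homeomorphic near points of corresponding strata.
\end{prop}

\begin{proof}
Choose open collars $c_p\colon\partial X_p\times[0,1)\to X_p$ \cite{Brown}. Set $\tau_q(x,0)=x$, and define $\tau_q$ on $S_q\times C_q^{\leq p}$ by induction on $p>q$:
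\[
\tau_q(x,(t,s))=c_p(\tau_q(x,t),s),\qquad (t,s)\in C_q^{<p}\times[0,1).
\]
This map preserves strata. It applies the collars indexed by $\supp t$ in increasing order, which gives \eqref{EqTubes}. A map is an open embedding as soon as it is one over each member of a finite closed cover of its target. So if $\tau_q$ is an open embedding over every cell of $\partial X_p$, it is one over $\partial X_p$, and then over $X_p$ by the formula. By induction it is one over every cell, hence over $X$.
\end{proof}

\begin{prop}\label{PropLinks}
A manifold complex is flat if and only if $|(q,p)|$ is homeomorphic to $S^{d_p-d_q-2}$ for all $q<p$. A flat complex is a cellulation of a closed $n$-manifold if and only if $|P_{>q}|$ is homeomorphic to $S^{n-d_q-1}$ for all $q$.
\end{prop}

\begin{proof}
The conditions are sufficient by Proposition \ref{PropTubes}. Suppose that $X$ is flat, and put $L=|(q,p)|$ and $k=d_p-d_q-2$. A point of $S_q$ has two bases of neighborhoods in $\partial X_p$, one given by $\tau_q$ and one by local flatness. After removing $S_q$, the first consists of spaces equivalent to $L$ and the second of spaces equivalent to $S^k$. In each basis the inclusions are homotopy equivalences. Interleaving the bases gives $L\simeq S^k$.

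The link of a vertex $r$ in $L$ is the join $|(q,r)|*|(r,p)|$, which is a $(k-1)$-sphere by induction on $k$. So $L$ is a closed $k$-manifold and a homotopy sphere, hence a sphere. The same argument, with $X$ in place of $\partial X_p$, applies to $|P_{>q}|$.
\end{proof}

\subsection{Stratified homotopy groups and exit paths}
\label{SubHomotopy}

Let $R(P)$ be the poset of non-empty chains in $P$. For a space $X$ stratified over $P$ and a chain $\sigma=\{p_0<\dots<p_k\}$, let $D(X)(\sigma)$ be the space of maps $\Delta^k\to X$ sending $\Delta^i\setminus\Delta^{i-1}$ to the stratum $p_i$ for all $i$. Here $\Delta^i$ is spanned by the first $i+1$ vertices. The stratified homotopy groups $s\pi_j$ of \cite{Douteau} are the homotopy groups of the $R(P)^{\op}$-diagram $D(X)$. A stratified map is a weak equivalence if it induces an isomorphism of posets and an objectwise weak equivalence of these diagrams. Two stratified spaces have the \emph{same stratified homotopy type} if they are connected by a zigzag of weak equivalences.

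We will use the following \emph{inward push}. Let $W$ be a compact manifold, $Y$ a metric space of diameter at most $1$, and $B\subset Y$ a closed subset. A collar gives a homotopy $r_s\colon W\to W$ with $r_0=\mathrm{Id}$ and $r_s(W)\subset\Int W$ for $s>0$. Any map $f\colon Y\to W$ is then homotopic rel $B$ to $y\mapsto r_{d(y,B)}(f(y))$, which sends $Y\setminus B$ into $\Int W$.

\begin{prop}\label{PropDiagram}
For a manifold complex $X$, the diagram $D(X)$ is naturally weakly equivalent to $\sigma\mapsto X_{\min\sigma}$. If $X$ is free, then $s\pi_0$ is trivial, $s\pi_1$ is a diagram of free groups, and $s\pi_j=0$ for $j\geq 2$.
\end{prop}

\begin{proof}
Let $\overline D(\sigma)$ be the space of maps $\Delta^k\to X$ sending each $\Delta^i$ into $X_{p_i}$. It contains $D(X)(\sigma)$, and it contains $X_{p_0}$ as the constant maps. Both inclusions are natural in $\sigma$.

For both $D(X)$ and $\overline D$, restriction from $\sigma$ to $\sigma\setminus\{p_k\}$ is a trivial Serre fibration. Indeed, a lifting problem against $S^{m-1}\subset D^m$ is a map to $X_{p_k}$ defined on $D^m\times\Delta^{k-1}\cup S^{m-1}\times\Delta^k$. This subspace is a retract of $D^m\times\Delta^k$, so the map extends. In the case of $D(X)$, we then push the extension inward. Evaluation at the first vertex thus gives weak equivalences $D(X)(\sigma)\to S_{p_0}$ and $\overline D(\sigma)\to X_{p_0}$. Since $S_{p_0}\subset X_{p_0}$ is a homotopy equivalence, both inclusions are weak equivalences.
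\end{proof}

\begin{defin}
The \emph{exit-path category} $\Exit(X)$ of a manifold complex has the points of $X$ as objects. For $y\in S_p$, the morphisms $x\to y$ are the homotopy classes of paths from $x$ to $y$ in $X_p$. There are none if $x\notin X_p$.
\end{defin}

By the inward push, the space of exit paths from $x$ to $y$ is weakly equivalent to the space of all paths from $x$ to $y$ in $X_p$. So this is the usual exit-path category. When $X$ is free, these path spaces have contractible components, and $\Exit(X)$ is equivalent to the exit-path $\infty$-category of \cite[Appendix A]{Lurie}.

\begin{defin}
A \emph{$P$-complex} is either a manifold complex $Y$ with cells $Y_p$, $p\in P$, or a CW complex $Y$ covered by subcomplexes $Y_p$ such that $Y_p\cap Y_r=\bigcup_{q\leq p,r}Y_q$. For a down-closed subset $Q\subset P$, we put $Y_Q=\bigcup_{q\in Q}Y_q$, and we abbreviate $Y_{P_{<p}}$ to $Y_{<p}$. A \emph{cellwise equivalence} is a map of $P$-complexes $Y\to Y'$ which restricts to homotopy equivalences $Y_p\to Y'_p$.
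\end{defin}

\begin{prop}\label{PropEquivalences}
For free complexes $X$ and $X'$, the following are equivalent.
\begin{enumerate}
\item $X$ and $X'$ have the same stratified homotopy type.
\item The categories $\Exit(X)$ and $\Exit(X')$ are equivalent.
\item For some identification of their posets, there is a cellwise equivalence $X\to X'$.
\end{enumerate}
Moreover, let $\E=\Exit(X)$ and let $\E_{\leq p}$ be the full subcategory on the points of $X_p$. Then there is a cellwise equivalence $X\to|\E|$, where $|\E|_p=|\E_{\leq p}|$.
\end{prop}

\begin{proof}
A cellwise equivalence can be made stratum-preserving one cell at a time, by the inward push and homotopy extension. It is then a weak equivalence by Proposition \ref{PropDiagram}, and it induces an equivalence of exit-path categories. So (3) implies (1) and (2).

The pairs $(X_p,\partial X_p)$ are cofibered and have CW homotopy type. A map out of the $P$-diagram $p\mapsto X_p$ can therefore be lifted, up to homotopy and cell by cell, through any objectwise weak equivalence. To prove (3), it is enough to connect the diagrams $(X_p)$ and $(X'_p)$ by a zigzag of objectwise weak equivalences.

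Assume (1). The $P$-diagram
\[
p\mapsto\hocolim_{\sigma\in R(P_{\leq p})^{\op}}D(X)(\sigma)
\]
is an invariant of the stratified homotopy type. The functor $\min\colon R(P_{\leq p})^{\op}\to P_{\leq p}$ is homotopy cofinal, since its comma category under $q$ is the contractible poset $R([q,p])^{\op}$. By Proposition \ref{PropDiagram}, the displayed diagram is weakly equivalent to $(X_p)$. This gives (3).

Finally, the functor from $\E_{\leq p}$ to the fundamental groupoid $\Pi_1(X_p)$ is natural in $p$. The points of $S_p$ span a reflective subcategory of $\E_{\leq p}$, on which this functor is an equivalence. So it induces a homotopy equivalence of nerves. As $X_p$ is aspherical, the diagrams $(X_p)$ and $(|\E_{\leq p}|)$ are weakly equivalent. This proves the last assertion. It also shows that (2) implies (3), because $P$ is the poset of isomorphism classes of $\E$.
\end{proof}

\begin{lemma}\label{LemmaSimple}
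A cellwise equivalence $Y\to Y'$ restricts to a homotopy equivalence $Y_Q\to Y'_Q$ for every down-closed $Q$. If $Y$ and $Y'$ are compact and $\Wh(\pi_1Y_p)=0$ for all $p$, these equivalences are simple.
\end{lemma}

\begin{proof}
Let $p$ be maximal in $Q$. Then $Y_Q$ is the union of $Y_{Q\setminus\{p\}}$ and $Y_p$ along $Y_{<p}$. Both claims follow by induction on the cardinality of $Q$, from the gluing lemma and from the sum formula for the Whitehead torsion of compact ANRs \cite{Chapman}.
\end{proof}

\section{Existence and uniqueness of free cellulations}
\label{SectionHaupt}

This section proves Theorems \ref{IntroExistence} and \ref{IntroHaupt}. We first show that two cellulations have a common subdivision after an isotopy (Proposition \ref{PropGeneralPosition}), with no control on the new cells. We then decompose $4$-manifolds (Theorem \ref{TheoFour}), and deduce that every flat complex has a free subdivision (Theorem \ref{TheoExistence}).

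\subsection{General position}
\label{SubGeneralPosition}

\begin{defin}\label{DefCommute}
Let $X$ and $Y$ be submanifolds of a manifold $U$, all without boundary. A \emph{tube} around $X$ is the germ along $X\times\{0\}$ of an open embedding $\tau\colon X\times\R^a\to U$ with $\tau(x,0)=x$. Let $\tau'\colon Y\times\R^b\to U$ be a tube around $Y$, and put $Z=X\cap Y$. The tubes \emph{commute} at $z_0\in Z$ if $Z$ is a manifold near $z_0$ and if, for $(z,u,v)$ near $(z_0,0,0)$ in $Z\times\R^a\times\R^b$,
\begin{itemize}
\item $\tau'(z,v)\in X$ and $\tau(z,u)\in Y$,
\item $\tau(\tau'(z,v),u)=\tau'(\tau(z,u),v)$,
\item this common value $\Phi(z,u,v)$ defines an open embedding $\Phi$ into $U$.
\end{itemize}
\end{defin}

This is an open condition on $z_0$. In the chart $\Phi$, one has $X=\{u=0\}$ and $Y=\{v=0\}$.

\begin{prop}\label{PropGeneralPosition}
Let $(S_p)_{p\in P}$ and $(S'_r)_{r\in P'}$ be cellulations of a closed manifold $M$. After an arbitrarily small ambient isotopy of the second, the components of the sets $S_p\cap S'_r$ form a subdivision of both.
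\end{prop}

\begin{proof}
By Proposition \ref{PropLinks}, the cones $C_p$ and $C'_r$ are Euclidean spaces, so the maps $\tau_p$ and $\tau'_r$ of Proposition \ref{PropTubes} are tubes. We arrange that $\tau_p$ and $\tau'_r$ commute everywhere, by induction along a linear extension of the product order on $P\times P'$. Isotopies always move the second cellulation together with all its tubes.

Suppose the pairs preceding $(p,r)$ have been treated. Let $(q,s)<(p,r)$, and let $\Phi(z,t,v)$ be the chart of Definition \ref{DefCommute} at a point of $Z=S_q\cap S'_s$. In this chart, $S_p\cap S'_r$ is the manifold $Z\times C_q(p)\times C'_s(r)$. At its points, equation \eqref{EqTubes} gives
\[
\tau_p(\Phi(z,t,v),u)=\Phi(z,t+u,v),\qquad \tau'_r(\Phi(z,t,v),w)=\Phi(z,t,v+w).
\]
Addition is an open embedding $C_q(p)\times C_p\to C_q$, and likewise for $C'_s$. Hence $\tau_p$ and $\tau'_r$ commute at all points of $S_p\cap S'_r$ near $Z$. These sets $Z$ cover the complement of $S_p\cap S'_r$ in the compact set $M_p\cap M'_r$. So the points where $\tau_p$ and $\tau'_r$ fail to commute form a compact set.

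Let $U$ be the union of the sets $S_{p'}\cap S'_{r'}$ with $(p',r')\geq(p,r)$. It is open, and $S_p\cap U$ and $S'_r\cap U$ are closed in it. Proposition \ref{PropCommute} gives a small isotopy, with compact support in $U$, after which $\tau_p$ and $\tau'_r$ commute. For a pair $(q,s)$ treated earlier, one of $S_q$ and $S'_s$ misses $U$, so this pair is not disturbed. The induction is complete.

Now, near a point of $Z=S_q\cap S'_s$, the set $M_p\cap M'_r$ is $Z\times C_q^{\leq p}\times (C'_s)^{\leq r}$ for every $(p,r)\geq(q,s)$. By Proposition \ref{PropLinks}, the factor $C_q^{\leq p}$ is a point if $p=q$, and is otherwise a half-space with the origin on its boundary. The same holds for the last factor. Therefore $M_p\cap M'_r$ is a compact manifold with interior $S_p\cap S'_r$. Its boundary is the union of the sets $S_q\cap S'_s$ with $(q,s)<(p,r)$, and these are locally flat in that boundary. Passing to components gives a flat complex. The same charts show that $S_q\cap S'_s$ is locally flat in $S_q$ and in $S'_s$.
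\end{proof}

\subsection{Cells of dimension four}
\label{SubFour}

We recall three results.
\begin{enumerate}
\item[(a)] If $W$ is a compact connected $4$-manifold, then $W\# N$ is smoothable for some closed simply connected $N$ with even intersection form. One takes for $N$ a sum of copies of $S^2\times S^2$, with one $E_8$ manifold if the Kirby--Siebenmann invariant of $W$ is non-zero \cite[Section 8.6]{FQ}.
\item[(b)] Let $V$ be a smooth simply connected $4$-manifold, and let $\delta_i$ be finitely many properly immersed discs whose boundaries form a link in $\partial V$. Assume that $\delta_i\cdot\delta_j=0$ for $i\neq j$. Assume also that there are classes $x_i\in H_2(V)$ of even square, with $x_i\cdot\delta_i=1$ and $x_i\cdot\delta_j=0$ for $i\neq j$. Then the $\delta_i$ are homotopic rel boundary to the first stages of disjoint smoothly embedded Casson handles (\cite{Casson}, \cite[Theorem 3.1]{Freedman}).
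\item[(c)] The union $T$ of the first six stages of a Casson handle is a smooth compact manifold with the homotopy type of a graph. Its attaching circle bounds in $T$ a topologically embedded disc with a product neighborhood (\cite[Theorems 1.1 and 4.4]{Freedman}; see \cite{ChaPowell}, where four stages are shown to suffice).
\end{enumerate}

\begin{theo}\label{TheoFour}
Let $W$ be a compact connected $4$-manifold. There are compact $4$-dimensional submanifolds $A$ and $B$ of $\Int W$, with $A\subset\Int B$, such that $B$ is a ball, $A$ has the homotopy type of a finite connected graph, and $W\setminus\Int A$ is smoothable.
\end{theo}

\begin{proof}
Choose $N$ as in (a), and fix a smooth structure on $W\# N=W^\circ\cup_{S^3}N^\circ$, where $\circ$ denotes the removal of an open ball. The open subset $U=\Int N^\circ$ is smooth and simply connected, and its intersection form is even and unimodular. Let $e_1,\dots,e_m$ be a basis of $H_2(U)$.

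Choose a smooth ball $B_0\subset U$, and discs in $B_0$ bounded by the components $L_i$ of a link, such that the $i$-th and $j$-th discs have intersection number $e_i\cdot e_j$ for $i\neq j$. This only prescribes the linking numbers of the $L_i$. The manifold $V=U\setminus\Int B_0$ is simply connected, and $\pi_2(V)=H_2(U)$. So $L_i$ bounds an immersed disc $\delta_i$ in $V$ which, with the disc in $B_0$, represents $e_i$. Then $\delta_i\cdot\delta_j=0$ for $i\neq j$, and the basis dual to $(e_i)$ provides the classes required in (b).

By (b) and (c), we obtain disjoint six-stage towers $T_i\subset V$, meeting $B_0$ in solid tori around the $L_i$. Each contains a topological $2$-handle $h_i$ attached to $B_0$ along $L_i$. Put
\[
R=B_0\cup\bigcup_iT_i,\qquad E=B_0\cup\bigcup_ih_i.
\]
These spaces have two properties.
\begin{itemize}
\item The quotient $R/E$ is the wedge of the spaces $T_i/(T_i\cap E)$. Each $T_i\cap E$ is a solid torus with a $2$-handle attached along its core, and is contractible. So $R/E$ has the homotopy type of a finite connected graph.
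\item Since $H_2(T_i)=0$, the core of $h_i$ is homologous rel boundary to the first stage of $T_i$. So $E$ is equivalent to a wedge of $2$-spheres representing the $e_i$, and $E\subset N^\circ$ is a homotopy equivalence.
\end{itemize}
Round the corners of $R$ and add a smooth exterior collar, so that $E\subset\Int R$. This does not change the homotopy type of $R/E$.

The $2$-handlebody $E$ has a unimodular form, so $\partial E$ is a homology sphere. It bounds a compact contractible manifold $\Delta$ \cite[Theorem $1.4'$]{Freedman}. Replace $E$ by $\Delta$, and set
\[
A=(R\setminus\Int E)\cup\Delta,\qquad B=(N^\circ\setminus\Int E)\cup\Delta.
\]
Then $A\simeq A/\Delta=R/E$ has the homotopy type of a graph. Likewise $B\simeq N^\circ/E$ is contractible. As $\partial B=S^3$, the manifold $B$ is a ball, and $W^\circ\cup B$ is homeomorphic to $W$. The complement of $\Int A$ in it is $(W\# N)\setminus\Int R$, which is smooth.
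\end{proof}

\subsection{The triangulation theorem and the Hauptvermutung}
\label{SubHaupt}

\begin{theo}\label{TheoExistence}
Every flat complex has a free subdivision in which all cells of dimension other than four are balls. In particular, every compact manifold has such a cellulation.
\end{theo}

\begin{proof}
We argue by induction on the dimension $m$ of the complex, the case $m=0$ being trivial.

Let $W$ be an $m$-cell with a handle decomposition. If there is more than one handle, apply Lemma \ref{LemmaCut} to the attaching region of the last one. This replaces $W$ by a ball and by $m$-cells having fewer handles in total, and it changes no other $m$-cell. After finitely many cuts, $W$ is divided into $m$-balls.

If $m\neq4$, every $m$-cell has a handle decomposition (\cite[Essay III]{KS}, \cite[Section 9.1]{FQ}). If $m=4$, we first cut each $4$-cell $W$ along the hypersurface $\partial A$ of Theorem \ref{TheoFour}. The piece $A$ is kept as a cell. The piece $W\setminus\Int A$ is smoothable, so it has a handle decomposition and can be divided into balls.

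All $m$-cells now have the required form. The cells of smaller dimension form a flat subcomplex, which we subdivide by induction. By Remark \ref{RemExtend}, this leaves the $m$-cells as they are.
\end{proof}

\begin{lemma}\label{LemmaCut}
Let $W$ be a cell of a flat complex $X$. Suppose that $W=W_+\cup W_-$ is split along a compact, proper, bicollared hypersurface $H=W_+\cap W_-$. There are a homeomorphism $h$ of $W$ and a subdivision of $X$, unchanged outside $W$, whose strata in $\Int W$ are the interiors of the components of $h(W_+)$, $h(W_-)$ and $h(H)$.
\end{lemma}

\begin{proof}
The closed manifold $\partial W$ has two cellulations. One is induced by $X$. The strata of the other are the components of $\partial H$ and of $\partial W\setminus\partial H$. Apply Proposition \ref{PropGeneralPosition}, and extend the isotopy over $W$ using a collar. Let $h$ be the resulting homeomorphism, and replace $H$ and $W_\pm$ by their images.

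Add to the common subdivision of $\partial W$ the interiors of the components of $H$, $W_+$ and $W_-$. The boundaries of these components are unions of strata, so we get a manifold complex. A stratum contained in $\partial H$ is locally flat in $\partial H$, hence also in $\partial W_\pm$, where $\partial H$ is bicollared. Any other stratum of $\partial W_\pm$ is either open in it, or locally flat in its open subset $(W_\pm\cap\partial W)\setminus\partial H$. So we have a subdivision of the subcomplex $W$, and Remark \ref{RemExtend} applies.
\end{proof}

\begin{theo}\label{TheoHaupt}
Let $f\colon M\to M'$ be a homeomorphism between closed manifolds with cellulations. Then $f$ is isotopic, by an arbitrarily small isotopy, to an isomorphism from a free subdivision of $M$ to a free subdivision of $M'$.
\end{theo}

\begin{proof}
Transport the cellulation of $M$ to $M'$ by $f$. Move it by Proposition \ref{PropGeneralPosition} until it has a common subdivision with the cellulation of $M'$. Then apply Theorem \ref{TheoExistence} to this common subdivision.
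\end{proof}

\begin{defin}\label{DefFine}
A cellulation of a closed $4$-manifold is \emph{fine} if every $4$-cell is contained in a subcomplex which is a compact simply connected $4$-manifold.
\end{defin}

\begin{prop}\label{PropFine}
Every closed $4$-manifold has a fine free cellulation, and subdivisions of fine cellulations are fine.
\end{prop}

\begin{proof}
A subcomplex remains one after subdivision, which gives the second claim. For the first, we may assume that $M$ is connected. Take $A\subset\Int B$ as in Theorem \ref{TheoFour}. The proof of Theorem \ref{TheoExistence} gives a cellulation whose $4$-cells are $A$ and some balls. The sphere $\partial B$ and its two sides form a second cellulation. Put it in general position by an isotopy so small that $B$ still contains $A$, and take a free common subdivision. Each $4$-cell now lies in $B$ or in one of the former balls, and all of these are subcomplexes.
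\end{proof}

\section{From stratified homotopy types to manifolds}
\label{SectionRealization}

Section \ref{SectionHaupt} attaches to each closed manifold a stratified homotopy type, well defined up to subdivision. We now show that this invariant is complete (Theorem \ref{TheoRigidity}), and that local Poincar\'e duality is enough to produce a manifold (Theorem \ref{TheoRecognition}).

\subsection{Filling aspherical Poincar\'e pairs}
\label{SubFilling}

In this section $F$ denotes a finitely generated free group, possibly trivial. The groups $F$ and $F\times\Z$ satisfy the Farrell--Jones conjectures, and their Whitehead groups vanish \cite{BL}.

Let $V$ be a closed manifold with a map $V\to K$ making $(K,V)$ a Poincar\'e pair, possibly non-orientable. A \emph{filling} is a compact manifold $W$ with $\partial W=V$, together with a homotopy equivalence $W\to K$ extending the given map.

\begin{prop}\label{PropFilling}
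Let $(K,V)$ be such a pair, of dimension $d$, with $K$ connected and aspherical. A filling exists in each of the following cases:
\begin{itemize}
\item $d\leq3$ and $\pi_1K=F$,
\item $d=4$ and $\pi_1K$ is trivial or infinite cyclic,
\item $d\geq5$ and $\pi_1K=F$ or $F\times\Z$.
\end{itemize}
\end{prop}

\begin{proof}
If $V$ is empty, the fundamental class forces $d\leq1$, and $K$ is equivalent to a point or a circle. Let $V$ be non-empty. Davis and Hillman \cite[Theorem 4]{DH} prove that a filling exists if $d\leq2$, if $d=4$ and $\pi_1K$ is elementary amenable, or if $d\geq5$ and $\pi_1K$ satisfies the Farrell--Jones conjectures in $K$- and $L$-theory.

For $d=3$ the argument is classical. Take for $K$ a wedge of $g$ circles. Duality gives $H_1(K,V;\Z F)=0$, so $V$ is connected and $\pi_1V\to F$ is onto. It also gives $\chi(V)=2-2g$. Make $V\to K$ transverse to the midpoints of the circles. Their preimage is a family of disjoint two-sided curves, and $\pi_1V\to F$ factors through the fundamental group of the dual graph. This graph has rank at least $g$, so some $g$ of the curves have connected complement. This complement is planar, by the value of $\chi(V)$. Attaching $2$-handles along these curves, and then a $3$-handle, yields a handlebody $W$ of genus $g$ with boundary $V$. The map to $K$ extends over $W$. It induces a surjection between free groups of rank $g$, which is an isomorphism.
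\end{proof}

\subsection{Rigidity of free cellulations}
\label{SubRigidity}

\begin{theo}\label{TheoRigidity}
Let $f\colon M\to M'$ be a cellwise equivalence between free cellulations of closed $n$-manifolds.
\begin{itemize}
\item If $n\neq4$, then $f$ is homotopic to a homeomorphism.
\item If $n=4$, then $M$ and $M'$ are $s$-cobordant. They are homeomorphic if the cellulation of $M$ is fine.
\end{itemize}
\end{theo}

\begin{proof}
Corresponding cells have the same dimension, by Proposition \ref{PropLinks}. By Lemma \ref{LemmaLow} and homotopy extension, we may assume that $f$ is a homeomorphism on every cell of dimension at most three. This settles the case $n\leq3$.

For $n\geq4$, regard $M'\times[0,1]$ as a free complex, with cells $M'_p\times\{0\}$, $M'_p\times\{1\}$ and $M'_p\times[0,1]$. We construct a complex $Z$ with the same poset and dimensions, with corresponding cells $M_p$, $M'_p$ and $Z_p$. We also construct a cellwise equivalence
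\[
g\colon Z\to M'\times[0,1]
\]
equal to $(f,0)$ on $M$ and to $(\mathrm{Id},1)$ on $M'$.

For $d_p\leq3$, let $Z_p$ be the mapping cylinder of the homeomorphism $M_p\to M'_p$. Let $d_p\geq4$, and suppose the construction done for all $q<p$. By Proposition \ref{PropTubes}, the complex
\[
V_p=M_p\cup M'_p\cup\bigcup_{q<p}Z_q
\]
is locally homeomorphic to $\partial(M'_p\times[0,1])$, so it is a closed manifold. By Lemma \ref{LemmaSimple}, the map $g\colon V_p\to\partial(M'_p\times[0,1])$ is a homotopy equivalence. Hence $(M'_p\times[0,1],V_p)$ is a Poincar\'e pair of dimension $d_p+1\geq5$. A filling, given by Proposition \ref{PropFilling}, provides $Z_p$ and the extension of $g$.

By Proposition \ref{PropTubes} again, $Z$ is a compact manifold with boundary $M\sqcup M'$. The maps $f$ and $g$ are simple homotopy equivalences by Lemma \ref{LemmaSimple}, so $Z$ is an $s$-cobordism. If $n\geq5$, it is homeomorphic to $M\times[0,1]$ rel $M$ \cite[Essay III]{KS}. The first coordinate of $g$ is then a homotopy from $f$ to a homeomorphism.

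Finally, let $n=4$ and let the cellulation of $M$ be fine. Identify the two $3$-skeleta by $f$, and number the $4$-cells $p_1,\dots,p_k$. Let $M^j$ be obtained by attaching to the $3$-skeleton the cells $M'_{p_i}$ for $i\leq j$ and the cells $M_{p_i}$ for $i>j$. Each $M^j$ is a closed manifold receiving a cellwise equivalence from $M$, and $M^0=M$, $M^k=M'$. It suffices to prove that $M^{j-1}\cong M^j$.

Choose a down-closed $Q$ containing $p_j$ such that $M_Q$ is a compact simply connected $4$-manifold. By Proposition \ref{PropTubes} and Lemma \ref{LemmaSimple}, the same holds for $M^{j-1}_Q$ and $M^j_Q$. These two manifolds have the same boundary, which lies in the $3$-skeleton. Join them by the complex consisting of $Z_{p_j}$ over $p_j$ and of product cells over the rest of $Q$. As above, this is an $h$-cobordism, and it is a product over the boundary. The simply connected five-dimensional $h$-cobordism theorem \cite[Theorem 7.1A]{FQ} gives a homeomorphism $M_Q^{j-1}\to M_Q^j$ fixing the boundary. It extends by the identity to $M^{j-1}\to M^j$.
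\end{proof}

\begin{lemma}\label{LemmaLow}
Let $W$ and $W'$ be compact connected manifolds of dimension $d\leq3$ with the homotopy type of a graph. A homotopy equivalence $f\colon W\to W'$ which restricts to a homeomorphism of the boundaries is homotopic rel $\partial W$ to a homeomorphism.
\end{lemma}

\begin{proof}
This is classical for $d\leq2$. For $d=3$, both manifolds are irreducible by the Poincar\'e conjecture, so they are handlebodies, possibly non-orientable \cite[Chapter 5]{Hempel}. Choose disjoint discs cutting $W$ into a ball. The images of their boundaries are null-homotopic in $W'$, and bound disjoint discs by Dehn's lemma. Cutting $W'$ along these discs gives a manifold bounded by a sphere, which is a ball. So $f|_{\partial W}$ extends to a homeomorphism. This homeomorphism is homotopic to $f$ rel $\partial W$, because $W'$ is aspherical and $W$ is obtained from $\partial W$ by attaching cells of dimensions two and three.
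\end{proof}

\begin{coro}\label{CoroClassification}
Let $M$ and $M'$ be closed $n$-manifolds with free cellulations, the first being fine if $n=4$. The following are equivalent.
\begin{enumerate}
\item $M$ and $M'$ are homeomorphic.
\item They have free subdivisions of the same stratified homotopy type.
\item They have free subdivisions with equivalent exit-path categories.
\end{enumerate}
\end{coro}

\begin{proof}
Theorem \ref{TheoHaupt} shows that (1) implies (2) and (3). Conversely, either of these gives a cellwise equivalence between free subdivisions, by Proposition \ref{PropEquivalences}. Subdivision preserves fineness, so Theorem \ref{TheoRigidity} applies.
\end{proof}

\subsection{The homotopy types of closed manifolds}
\label{SubRecognition}

\begin{defin}
A \emph{cell category} is a small category $\E$ with finitely many isomorphism classes of objects, such that for all objects $x$ and $y$,
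\begin{itemize}
\item $\Aut(y)$ is a finitely generated free group,
\item $\Aut(y)$ acts simply transitively on $\Hom(x,y)$, if this set is non-empty.
\end{itemize}
\end{defin}

All endomorphisms of $\E$ are invertible, so its isomorphism classes form a poset $P$. One may view $\E$ as a complex of free groups over $P$ in the sense of A. Haefliger \cite{Haefliger}, without the injectivity condition. Let $\E_{\leq p}$ and $\E_{<p}$ be the evident full subcategories. The objects of class $p$ span a reflective subcategory of $\E_{\leq p}$, so $|\E_{\leq p}|$ has the homotopy type of a finite graph.

\begin{defin}\label{DefPoincare}
A cell category $\E$ is \emph{Poincar\'e of dimension $n$} if there is a strictly increasing function $d\colon P\to\{0,\dots,n\}$ such that
\begin{enumerate}
\item $(|\E_{\leq p}|,|\E_{<p}|)$ is a Poincar\'e pair of dimension $d_p$, for all $p$,
\item $|(q,p)|$ has the integral homology of $S^{d_p-d_q-2}$ for all $q<p$, and $|P_{>q}|$ has the integral homology of $S^{n-d_q-1}$ for all $q$.
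\end{enumerate}
\end{defin}

\begin{theo}\label{TheoRecognition}
The exit-path category of a free cellulation of a closed $n$-manifold $M$ is a Poincar\'e cell category of dimension $n$, with classifying space equivalent to $M$. Conversely, if $\E$ is a Poincar\'e cell category of dimension $n\geq5$, then $|\E|$ is homotopy equivalent to a closed $n$-manifold.
\end{theo}

\begin{proof}
The first assertion follows from Propositions \ref{PropLinks} and \ref{PropEquivalences} and Lemma \ref{LemmaSimple}.

For the converse, we first choose a finite CW $P$-complex $Y$ with a cellwise equivalence $Y\to|\E|$. Given $Y_{<p}$, one takes for $Y_p$ the mapping cylinder of a cellular map from $Y_{<p}$ to a finite graph equivalent to $|\E_{\leq p}|$. Each $(Y_p,Y_{<p})$ is then a Poincar\'e pair of dimension $d_p$.

Let $Q=\{p\ |\ d_p\leq3\}$. We build a manifold complex $X$ over $Q$, with cells of dimension $d_p$, and a cellwise equivalence $X\to Y_Q$. Suppose that $X_{<p}$ has been built. Near its stratum $q$, it is the product of $\R^{d_q}$ with the cone on $|(q,p)|$. This interval is a sphere by Lemma \ref{LemmaSuspension}, so $X_{<p}$ is a closed $(d_p-1)$-manifold. Its map to $Y_{<p}$ is a homotopy equivalence, and we take for $X_p$ a filling of $(Y_p,X_{<p})$.

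Next, we build a manifold complex $N$ over $P$, with cells of dimension $d_p+1$, and a cellwise equivalence $N\to Y\times S^1$. Over $Q$, we take $X\times S^1$. Let $d_p\geq4$, and suppose that $N_{<p}$ has been built. Near its stratum $q$, it is the product of $\R^{d_q+1}$ with the cone on $|(q,p)|$. By Lemma \ref{LemmaSuspension}, it is a closed $d_p$-manifold. The pair $(Y_p\times S^1,N_{<p})$ is a Poincar\'e pair of dimension $d_p+1\geq5$, and $Y_p\times S^1$ is aspherical with group $F\times\Z$. Proposition \ref{PropFilling} provides $N_p$.

Applying Lemma \ref{LemmaSuspension} to the complexes $|P_{>q}|$, we see that $N$ is a closed manifold of dimension $n+1\geq6$. The map $N\to Y\times S^1$ is a simple homotopy equivalence by Lemma \ref{LemmaSimple}. We now use Farrell's fibering theorem, on each component, in the following form \cite{Farrell,Siebenmann,FLS}. If a closed manifold of dimension at least six is simple homotopy equivalent to the mapping torus of a self-equivalence of a finite complex, then the resulting map to $S^1$ is homotopic to a bundle projection with manifold fiber. Here the self-equivalence is the identity of $Y$. The fiber is a closed $n$-manifold homotopy equivalent to $Y$, hence to $|\E|$.
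\end{proof}

\begin{lemma}\label{LemmaSuspension}
Let $L$ be one of the complexes in condition (2) of Definition \ref{DefPoincare}, with the homology of $S^k$. If $k\leq2$, then $L$ is a sphere. For every $k$, the product of $\R$ with the open cone on $L$ is a manifold of dimension $k+2$.
\end{lemma}

\begin{proof}
The link of a $j$-simplex of $L$ is a join of complexes from condition (2), and has the homology of $S^{k-j-1}$. So $L$ is a closed polyhedral homology $k$-manifold, and it is a sphere if $k\leq2$. Let $k\geq3$. The double suspension $S^1*L$ is a polyhedral homology manifold of dimension at least five. Its vertex links are suspensions of connected complexes, and so are simply connected. Such a polyhedron is a manifold by the theorem of R. Edwards and J. Cannon \cite{Edwards,Cannon}. The space in the statement is an open subset of $S^1*L$.
\end{proof}

Together with Theorem \ref{TheoExistence}, this proves Theorem \ref{IntroRecognition}. The same construction tells which categories come from cellulations. We keep the notation $X$ and $Y$ of the proof above, which makes sense for any $n$. When $d_p=4$, the complex $X_{<p}$ is a closed $3$-manifold by Lemma \ref{LemmaSuspension}.

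\begin{prop}
A Poincar\'e cell category $\E$ of dimension $n$ is equivalent to the exit-path category of a free cellulation of a closed $n$-manifold if and only if
\begin{itemize}
\item the complexes in condition (2) of Definition \ref{DefPoincare} are spheres,
\item the pair $(Y_p,X_{<p})$ has a filling whenever $d_p=4$ and $\pi_1Y_p$ has rank at least two.
\end{itemize}
\end{prop}

\begin{proof}
Let $\E\simeq\Exit(M)$. The first condition is Proposition \ref{PropLinks}. By Lemma \ref{LemmaLow}, $X$ is isomorphic to the $3$-skeleton of $M$, compatibly up to cellwise homotopy with the maps to $|\E|$. So the $4$-cells of $M$ are fillings.

Conversely, under the two conditions, Propositions \ref{PropTubes} and \ref{PropFilling} allow the construction of $X$ to continue over all of $P$. By Proposition \ref{PropLinks}, the result is a free cellulation of a closed $n$-manifold $M$, with a cellwise equivalence $M\to|\E|$. For $y$ of class $p$, the set $\Hom(x,y)$ is the set of homotopy classes of paths from $x$ to $y$ in $|\E_{\leq p}|$. Thus $\E$ and $\Exit(M)$ are the Grothendieck constructions of the equivalent diagrams $p\mapsto\Pi_1|\E_{\leq p}|$ and $p\mapsto\Pi_1M_p$, up to equivalence.
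\end{proof}

\begin{remark}
Non-trivial groups are necessary in Theorems \ref{IntroExistence} and \ref{IntroRecognition}, by an argument that goes back to Galewski and Stern \cite{GSFive}. Let $\E$ be a connected Poincar\'e cell category of dimension five with trivial groups. Then $|\E|$ is equivalent to the polyhedral homology manifold $K=|P|$. The links of the edges of $K$ define a class $c\in H^4(K;\Theta)$, where $\Theta$ is the homology cobordism group of homology $3$-spheres. Its image under the Rokhlin homomorphism $\mu$ is the Kirby--Siebenmann class $\ks$ of a topological reduction of the Spivak fibration \cite{GS}. Let $\widetilde w_1$ be the twisted integral lift of $w_1$, and put $\theta=\langle c\cup\widetilde w_1,[K]\rangle\in\Theta$. Then $2\theta=0$ and $\mu(\theta)=\langle\Sq^1\ks,[K]\rangle$, so Manolescu's theorem \cite{Manolescu} gives $\Sq^1\ks=0$.

Changing the reduction changes $\ks$ by the sum of a square and of the reduction of an integral class \cite[Annex C]{KS}. So $\Sq^1\ks$ is a homotopy invariant. It is non-zero for the closed $5$-manifold of \cite{GSFive}, which therefore has no cellulation with contractible cells. We do not know whether infinite cyclic groups always suffice.
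\end{remark}

\appendix

\section{A property of pairs of tubes}
\label{AppendixTubes}

Topological transversality is not symmetric in the two submanifolds. We show that it can be made so when both have tubes. Manifolds have no boundary in this appendix, and smallness refers to a fixed metric. Let $H$ be a hypersurface of a manifold $U$, closed as a subset. We use two known results.

\begin{enumerate}
\item[(T)] Let $Y\subset U$ be a submanifold, closed as a subset, with a tube $\tau'\colon Y\times\R^b\to U$. Say that $H$ is \emph{transverse} at a point of $H\cap Y$ if, near this point, $H\cap Y$ is a hypersurface of $Y$ and $H=\tau'((H\cap Y)\times\R^b)$. Let $C\subset D$ be closed subsets of $U$, with $D\setminus C$ relatively compact. If $H$ is transverse near $C$, then an arbitrarily small ambient isotopy, supported in any given neighborhood of $\overline{D\setminus C}$, makes it transverse near $D$.
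\item[(C)] Let $C\subset D$ be closed subsets of $H$. Let $\beta$ and $\beta'$ be bicollars of $H$ defined near $D$, which induce the same coorientation and agree near $C$. Then an arbitrarily small ambient isotopy, fixed on $H$ and supported in any given neighborhood of $\overline{D\setminus C}$, carries $\beta'$ to $\beta$ near $D$.
\end{enumerate}
Statement (T) is the microbundle transversality theorem of Kirby--Siebenmann, Marin and Quinn, valid in all dimensions (\cite[Essay III]{KS}, \cite{Marin,QuinnTransversality}, \cite[Section 9.5]{FQ}). Smallness follows from the relative statement: cover $\overline{D\setminus C}$ by $\dim U+1$ families of pairwise disjoint small compact sets, and treat the families in turn. Statement (C) is the local uniqueness of collars \cite[Essay I, Appendix A]{KS}, applied on both sides of $H$.

\begin{prop}\label{PropCommute}
Let $X$ and $Y$ be submanifolds of $U$, closed as subsets, with tubes $\tau$ and $\tau'$. Suppose that the tubes commute at all points of $X\cap Y$ outside a compact set. Then an arbitrarily small, compactly supported ambient isotopy of $(Y,\tau')$ makes them commute everywhere.
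\end{prop}

\begin{proof}
We use induction on the codimension $a$ of $X$. If $a=0$, the tubes commute trivially. Let $a\geq1$. We may replace $U$ by any open neighborhood of $X$, so we assume that $\tau$ identifies $U$ with an open subset of $X\times\R^a$. Let $H$ be the hypersurface $\{u_a=0\}$, with the bicollar $\beta$ given by the coordinate $u_a$. We view $\beta$ as a tube around $H$.

\emph{Step 1: making $H$ transverse near $X$.} Let $B\subset H\cap Y$ be the closed set where $\beta$ and $\tau'$ do not commute. Wherever $\tau$ and $\tau'$ commute, so do $\beta$ and $\tau'$. Hence $B\cap X$ is compact, and $X$ has a closed neighborhood $D$ such that $B\cap D$ is compact. Let $C$ be obtained from $D$ by removing a relatively compact open neighborhood of $B\cap D$. Then $H$ is transverse near $C$. Statement (T) gives a compactly supported isotopy $h_t$ such that $h_1(H)$ is transverse near $D$. We choose it so small that $h_1(X)\subset D$. After moving $(Y,\tau')$ by $h_t^{-1}$, the hypersurface $H$ is transverse near $X$.

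\emph{Step 2: making $\beta$ and $\tau'$ commute near $X$.} Put $G=X\cap Y$. There is a closed subset $G_0\subset G$, with relatively compact complement, at whose points $\tau$ and $\tau'$ commute. Near $G$, the set $H\cap Y$ is a hypersurface of $Y$, cooriented by the sign of $u_a$. So it has a bicollar $\gamma$ in $Y$ near $G$, with this coorientation \cite{Brown}. Near $G_0$, the restriction of $\beta$ is another such bicollar. By (C), applied in $Y$, we may choose $\gamma$ equal to $\beta$ near $G_0$. The formula
\[
\beta'(\tau'(z,v),s)=\tau'(\gamma(z,s),v),\qquad z\in H\cap Y,
\]
defines a bicollar $\beta'$ of $H$ near $G$. It commutes with $\tau'$, and it agrees with $\beta$ near $G_0$. By (C), a small compactly supported isotopy fixed on $H$ carries $\beta'$ to $\beta$ near $G$. Move $(Y,\tau')$ by this isotopy. The set $G$ is unchanged, and $\beta$ and $\tau'$ now commute at each of its points.

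\emph{Step 3: induction inside $H$.} Remove from $U$ the closed set where $\beta$ and $\tau'$ do not commute, which is disjoint from $X$. Then $\tau'$ restricts to a tube around $Y\cap H$ in $H$, and $\tau$ restricts to a tube around $X$ in $H$. Near $H\cap Y$, both tubes are obtained from their restrictions by taking a product with the coordinate $u_a$. So $\tau$ and $\tau'$ commute at a point exactly when their restrictions do. This is the case outside a compact set, as all isotopies so far had compact support.

The codimension of $X$ in $H$ is $a-1$. By induction, a small compactly supported isotopy $k_t$ of $H$ makes the restricted tubes commute. Extend it to $U$ by
\[
\beta(w,s)\mapsto\beta(k_{t\lambda(s)}(w),s),
\]
where $\lambda\colon\R\to[0,1]$ equals $1$ near $0$ and has sufficiently small support. This isotopy is small and compactly supported. It preserves $H$ and is a product near $H$, so $\beta$ and $\tau'$ still commute after it. Therefore $\tau$ and $\tau'$ commute at every point of $X\cap Y$.
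\end{proof}

\end{document}
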